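# A connecting lemma for topologically expanding rational maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rivera-Letelier proved a connecting lemma for rational maps that are backward contracting with a large constant and whose Julia set is not the sphere. We prove a connecting and shadowing lemma assuming only that pull-backs of small discs shrink, with no rate. The Julia set may be the sphere, and the new critical orbits may be recurrent. Flexible Lattès maps are the only exceptions. In particular, every Collet–Eckmann rational map is a limit of hyperbolic maps.

## 1. Introduction

Let $R$ be a rational map of degree $d\ge2$. Let $J$ be its Julia set and $C$ the set of its critical points in $J$. Distances are spherical. A *pull-back of order $n$* of a set $X$ is a component of $R^{-n}(X)$. For $c\in C$, let $\tilde B(c,\delta)$ be the component of $R^{-1}(B(R(c),\delta))$ containing $c$, and put $\tilde B(\delta)=\bigcup_{c\in C}\tilde B(c,\delta)$.

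A *$\delta$-perturbation* of $R$ is a map $g$ equal to $R$ outside $\tilde B(\delta)$ and to $\xi_c\circ R$ on $\tilde B(c,\delta)$, where $\xi_c$ is a homeomorphism equal to the identity outside $B(R(c),\delta)$.

The map $R$ is *backward contracting with constant $r>1$*, or BC($r$), if the following holds for all small $\delta$: every pull-back $W$ of $\tilde B(r\delta)$ of order at least 1 with $\operatorname{dist}(W,R(C))\le\delta$ has diameter less than $\delta$. As in [RL, §2.1], this definition includes the assumption that no point of $C$ is eventually mapped to another.

### Previous results

Rivera-Letelier's Connecting Lemma [RL] says the following. Suppose $J\ne\hat{\mathbb C}$ and $R$ is BC($r$) for a sufficiently large $r$ depending on $R$. Let $g$ be a quasiregular $\delta$-perturbation such that the $R$-orbits of the points $g(c)$, $c\in C$, avoid $\tilde B(2\delta)$. Then, for small $\delta$, $g$ is semiconjugate to a rational map near $R$ by a map near the identity. (We localize the perturbation near $C$, as in Theorem C of [RL], from which the lemma is deduced.) I know of no later strengthening.

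Approximation by hyperbolic maps is known for several related classes:

- finitely renormalizable polynomials without neutral cycles [KS];
- Misiurewicz maps, and Collet–Eckmann maps with $J\neq\hat{\mathbb C}$ (see [A], [BG], [ABC]);
- Collet–Eckmann maps with $J=\hat{\mathbb C}$ that satisfy additional recurrence conditions [AGMV].

Astorg, Gauthier, Mihalache and Vigny ask in [AGMV] whether it holds for every Collet–Eckmann map.

### New results

Call $R$ *topologically expanding* if there is $\rho_*>0$ such that
$$\sup\{\operatorname{diam}W:\ W\text{ is a pull-back of order }n\text{ of }B(x,\rho_*),\ x\in J\}\longrightarrow0\quad(n\to\infty).$$
Exponential convergence is the Topological Collet–Eckmann condition. It holds for Collet–Eckmann maps, which by definition here have no parabolic cycles [PRS]. It does not imply backward contraction [RL, §1.2].

**Theorem A.** *Let $R$ be topologically expanding and not a flexible Lattès map. For every $\varepsilon>0$ there is $\delta>0$ with the following property. For every $\delta$-perturbation $g$ there is a rational map $Q$ of degree $d$, $\varepsilon$-close to $R$, with critical points $c_Q$ ($c\in C$), such that:*

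1. *$\operatorname{dist}(Q^n(c_Q),g^n(c))<\varepsilon$ for all $n\ge0$ and $c\in C$.*
2. *Suppose no continuum or point $Z$ meeting $C$ satisfies both $g^p(Z)\subset Z$ for some $p\geq1$ and $\operatorname{diam}g^i(Z)<\varepsilon$ for all $i\ge0$. Then there is a continuous surjection $h$ of the sphere, $\varepsilon$-close to the identity, with $h\circ g=Q\circ h$ and $h(c)=c_Q$.*

Critical orbit relations are allowed in Theorem A, and part 1 places no condition on the orbits of $g$.

**Theorem B.** *If $R$ is BC($r$) for some $r>1$ and has no parabolic cycle, then $R$ is topologically expanding.*

Such a map therefore has no Cremer point. Together with [RL, Corollary 8.3], this answers the question on Cremer points in [RL, §1.5].

**Corollary C.** *Let $R$ be as in Theorem B and not a flexible Lattès map. Put $\kappa=\max\{2,r/(r-1)\}$. Given $\varepsilon>0$, for all small $\delta$ the maps $Q$ and $h$ of Theorem A exist for every $\delta$-perturbation $g$ such that the $R$-orbits of the points $g(c)$ avoid $\tilde B(\kappa\delta)$.*

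Thus, in the absence of parabolic cycles, the Connecting Lemma holds with the universal constant $r=2$, and $J$ may be the sphere.

**Corollary D.** *Every topologically expanding rational map is a limit of hyperbolic maps. If its Julia set is the sphere, its class lies in the support of the bifurcation measure.*

This answers the question of [AGMV].

**Proposition E.** *Theorem A and Corollary C fail for every flexible Lattès map.*

Two features of [RL] are not recovered here: parabolic cycles, and the uniform dilatation bound in its Theorem D(3). A parabolic cycle forces $J\ne\hat{\mathbb C}$. So [RL] and Corollary C together give the Connecting Lemma for all sufficiently backward contracting maps other than flexible Lattès maps.

**Method.** We build a puzzle from topological expansion alone. The rigidity theorem of Kozlovski and van Strien then shows that the associated parapuzzle shrinks to $R$. Finally, a degree argument realizes the combinatorics of $g$ inside the parapuzzle. Parapuzzles go back to Branner–Hubbard and Yoccoz, and rigidity was used for hyperbolic approximation in [KS].

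## 2. Tools

### Box mappings

We use *box mappings* $F:U\to V$ of the following kind.

- $V\subset\mathbb C$ is a finite union of Jordan discs with disjoint closures.
- $U$ is a union of Jordan discs with pairwise disjoint closures, each compactly contained in $V$.
- $F$ is holomorphic, has finitely many critical points, and maps each component of $U$ properly onto a component of $V$.

*Puzzle pieces* are the components of the sets $F^{-n}(V)$, and $K(F)=\bigcap_nF^{-n}(V)$. The *fibre* of $x\in K(F)$ is the intersection of the puzzle pieces containing it.

The map $F$ is *dynamically natural* in the sense of [CDKS] whenever the following two conditions hold.

- **(N1)** The annuli between the components of $U$ and the components of $V$ containing them have moduli bounded below.
- **(N2)** The points of $K(F)$ whose orbits avoid a puzzle neighbourhood of the critical set form a set of area zero.

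It is *non-renormalizable* if no iterate has a polynomial-like restriction with connected Julia set. This holds if no critical fibre is periodic. In that case all periodic points are repelling, by the Schwarz lemma.

We need the following special case of [CDKS, Theorem 6.1], which originates in [KS].

**Theorem 2.1.** *Let $F:U\to V$ and $\tilde F$ be dynamically natural, non-renormalizable box mappings.*

*(a) Every fibre is a point.*

*(b) Suppose $F$ and $\tilde F$ are conjugate by an orientation-preserving homeomorphism that agrees on $V\setminus U$ with a quasiconformal homeomorphism $H$ of the sphere. Then they are conjugate by a quasiconformal map that agrees with $H$ on $V\setminus U$.*

We also use two standard facts.

- *Gluing lemma* [DH]. Suppose a homeomorphism of the sphere agrees on a compact set with a quasiconformal homeomorphism of the sphere, and is quasiconformal off that set. Then it is quasiconformal.
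- *Extension of motions* [BR], [Mi]. A holomorphic motion over a ball in $\mathbb C^k$ extends, over a smaller ball, to a holomorphic motion of the sphere. The extension is jointly continuous and consists of quasiconformal maps.

### Essential maps

A *cell* is a space homeomorphic to $\mathbb R^k$, $k\ge0$. Let $\Omega$ be locally compact and metrizable. A *modification* of a continuous map on $\Omega$ is a continuous map that agrees with it outside a compact set. A proper map $\Theta:\Omega\to D$ to a cell is *essential* if all its modifications are surjective. In particular, $\Omega$ is then non-empty.

**Lemma 2.2.**

*(a) Being essential is invariant under proper homotopy.*

*(b) Let $\Theta=(\Theta',\Theta''):\Omega\to D'\times D''$ be essential, let $D_1\subset D'$ be an open cell, and let $t\in D''$. Then $\Theta':\Theta^{-1}(D_1\times\{t\})\to D_1$ is essential.*

*(c) If $\Theta$ is proper and not essential, every finite subset of $D$ is omitted by some modification.*

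*Proof.* (a) Let $\Theta_s$ be a proper homotopy, and let a modification $\Theta_1^*$ of $\Theta_1$ omit $y$. Choose a compact set $X$ outside which $\Theta_1^*=\Theta_1$ and all $\Theta_s$ omit $y$. Take a compactly supported continuous function $s:\Omega\to[0,1]$ equal to 1 near $X$. The map equal to $\Theta_1^*$ on $X$ and to $\Theta_{s(\lambda)}(\lambda)$ elsewhere is a modification of $\Theta_0$ omitting $y$.

(b) A modification of the restriction extends by $\Theta'$ to the closed set $\{\Theta''=t\}$. By Tietze's theorem it extends further to a modification of $\Theta'$ on $\Omega$. Paired with $\Theta''$, this takes every value $(y,t)$ with $y\in D_1$. It can do so only on $\Theta^{-1}(D_1\times\{t\})$.

(c) A non-surjective modification is proper, so it omits a ball. Compose it with a compactly supported homeomorphism of $D$ that stretches this ball over the finite set. ∎

## 3. The puzzle

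In §§3–7, $R$ is topologically expanding and $C\ne\emptyset$. If $C=\emptyset$, Theorem A is trivial.

All pull-backs of $B(x,\rho)$, $x\in J$, are uniformly small when $\rho$ is small. This follows from the hypothesis for large orders and from continuity for bounded orders.

Now let $L\subset J\setminus C$ be compact and forward invariant. Small discs pull back univalently along orbits in $L$ and shrink, so $R$ is uniformly expanding on $L$. In particular, all cycles in $J$ are repelling. There are no rotation domains, since pull-backs of a disc inside one do not shrink. Hence the Fatou set consists of attracting basins.

Fix a finite set $S\subset J$ that contains $C$, meets $\omega(c)$ for every $c\in C$, and contains at most one point of each cycle. Choose coordinates with $\infty\in J\setminus S$.

**Proposition 3.1.** *There are arbitrarily small, pairwise disjoint, simply connected domains $V_+^s$ and Jordan discs $V^s$, with $s\in V^s\Subset V_+^s$ for $s\in S$, whose unions $V_+$ and $V$ satisfy*
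$$R^n(\partial V)\cap V_+=\emptyset\qquad(n\ge1).\tag{1}$$

The chaining argument below comes from [RL, §6] and [PR]. We apply it to dynamically defined neighbourhoods, in the spirit of the visual metrics of [HP]. This removes the need for a rate of shrinking.

*Proof.* Choose small radii $\rho_0<\rho_1<\rho_2<\rho_3<\rho_*$ with common difference $\gamma$ such that:

- no pull-back of $B(x,\rho_3)$, $x\in J$, contains two critical values;
- if $s\in S$ has period $q$, the branch of $R^{-q}$ fixing $s$ maps $B(s,\rho_3)$ into $B(s,\rho_0)$.

By the first condition, all pull-backs of the discs $B(x,\rho_i)$ are simply connected. Let $N$ be a multiple of all the periods $q$, so large that pull-backs of these discs of order at least $N$ have diameter less than $\gamma$.

Enumerate $S=\{s_1,\dots,s_l\}$ so that $s_j$ can lie in the forward orbit of $s_i$ only if $i\le j$. For large $k$, put $k(s_j)=(k+j)N$. Let $B_i^s$ be the pull-back of order $k(s)$ of $B(R^{k(s)}(s),\rho_i)$ that contains $s$, and let $B_i=\bigcup_sB_i^s$. The sets $B_i^s$ shrink to $s$ as $k\to\infty$.

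**Claim.** *For large $k$ and $i\le2$, a pull-back $W$ of $B_3^{s'}$ of order $n\geq1$ that meets $B_i^s$ is contained in $B_{i+1}^s$.*

Suppose first that $n+k(s')-k(s)\ge N$. Then $R^{k(s)}(W)$ has diameter less than $\gamma$ and meets $B(R^{k(s)}(s),\rho_i)$, which gives the claim.

Otherwise $n<lN$, so for large $k$ we must have $R^n(s)=s'$. The enumeration then forces $s=s'$. So $s$ is periodic and, for large $k$, $W$ is the pull-back containing $s$. The second condition on the radii gives $W\subset B_0^s$. This proves the claim.

Put $Y_n=\bigcup_{j=0}^nR^{-j}(B_2)$ and $Y=\bigcup_nY_n$. We show by induction that the component of $Y_n$ containing $s$ lies in $B_3^s$. This is clear for $n=0$. Let $X$ be a component of $R^{-1}(Y_n)$, and let $j\ge1$ be minimal such that $R^j(X)$ meets $B_2$. Then $R^j(X)$ is a connected subset of $Y_n$, so it lies in $B_3$. By the claim, $X\subset B_3^s$ whenever $X$ meets $B_2^s$. Since $Y_{n+1}=B_2\cup R^{-1}(Y_n)$, the induction is complete.

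The same minimality argument now gives:
$$\text{each component of }R^{-n}(Y)\text{ lies in a pull-back of }B_3\text{ of order at least }n.\tag{2}$$

Let $G$ be the component of $B_0\cup R^{-1}(Y)$ containing $s$. By (2) and the claim, $G\subset B_1^s$.

Given $\eta>0$, take $n$ so large that the components of $R^{-n}(Y)$ have diameter less than $\eta$. The set $B_0\cup\bigcup_{1\le j<n}R^{-j}(B_2)$ is semialgebraic, so it is a finite union of connected sets of diameter less than $\eta$. Every component of $R^{-n}(Y)$ contained in $G$ meets one of them. Hence $G$ is a finite union of connected sets of diameter less than $3\eta$.

By Sierpiński's criterion, $\overline G$ is a locally connected continuum. It has no cut point, because $G$ is open and connected. Its complementary components are therefore Jordan domains [W, Chapter VI].

Let $V^s$ be the exterior of the complementary component that contains $\hat{\mathbb C}\setminus B_2^s$, and put $V_+^s=B_2^s$. Since $\partial V^s\subset\partial G$ is disjoint from $R^{-1}(Y)$, we get (1). ∎

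Fix such sets, with $V_+$ disjoint from the orbits of the Fatou critical points and from a neighbourhood of $\infty$ and of the attracting cycles. Take them so small that all pull-backs of $V_+$, and their images under $R$, are small compared with the sphere.

Let $K$ be the set of points whose orbits avoid $V$. The set $K\cap J$ is uniformly expanding and nowhere dense, so it has area zero. By the choice of $S$, the orbit of every $c\in C$ visits $V$ infinitely often.

### The first return map

Suppose $z$ first enters $V$ at time $m\ge0$. Let $W\subset W_+$ be the pull-backs of $V$ and $V_+$ of order $m$ containing $z$. For $i<m$, the set $R^i(W_+)$ misses $\partial V$ by (1), and hence misses $V$. Thus $R^m$ is univalent on $W_+$, and $W$ is a Jordan disc with boundary in $K$.

These *landing domains* $W$ are the components of $\hat{\mathbb C}\setminus K$. Their closures are disjoint. Indeed, by (1), two landing domains with a common boundary point have the same $m$, hence the same $W_+$, and so they coincide.

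Let $F:U\to V$ be the first return map. Each component $U'$ of $U$ is a component of the preimage of a landing domain. The closures of these components are disjoint because $R(C)\cap K=\emptyset$. By (1), $F|U'$ extends to a proper map of degree at most $d$ from a simply connected domain $U'_+\subset V$ onto a component of $V_+$. So $F$ is a box mapping satisfying (N1).

**Lemma 3.2.** *$F$ satisfies (N2).*

*Proof.* Fix a puzzle neighbourhood of $C$, and let $X\subset K(F)$ be the set of points whose orbits avoid it. Each $V^s$ meets $J$, so a finite chain of branches of $F$ leads from $V^s$ to a critical component of $V$. Hence $V^s$ contains a disc $\Delta_s$ disjoint from $X$.

Let $x\in X$, and let $P_n(x)$ be the component of $F^{-n}(V)$ containing $x$. The degree of $F^n|P_n(x)$ is bounded, because only the last boundedly many steps can be critical. Using the domains $U'_+$, the map $F^{n+1}|P_{n+1}(x)$ extends to a proper map of bounded degree from a simply connected subdomain of $P_n(x)$ onto some $V_+^s$.

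The annuli $P_n(x)\setminus\overline{P_{n+1}(x)}$ therefore have moduli bounded below, and the pieces shrink to $x$. By the Koebe theorem for maps of bounded degree, the preimage of $\Delta_s$ fills a definite proportion of $B(x,\operatorname{diam}P_{n+1}(x))$. So $X$ contains no density point of itself. ∎

### Pieces on the sphere

Let $f$ be $R$, or a $\delta$-perturbation for which each $B(R(c),\delta)$ lies in a landing domain. Let $K_n(f)$ be the closed, forward invariant set of points whose $f$-orbits visit $V$ at most $n$ times, counting time 0. Thus $K_0(f)=K$.

The components of the complement of $K_n(f)$ are the *pieces of depth $n$*. Since $f$ is locally equivalent to a power map, induction on $n$ gives the following properties.

- The pieces of depth $n$ are Jordan discs. They form a *null family*: only finitely many have diameter above any given positive bound.
- Each piece of depth $n+1$ is compactly contained in a piece of depth $n$.
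- A piece of depth $n$ outside $V$ maps homeomorphically onto a piece of depth $n$.
- A piece of depth $n\geq1$ inside $V$ maps onto a piece of depth $n-1$. On closures this map is a homeomorphism, unless the piece contains some $c\in C$. In that case it is equivalent to a power map branched at $c$.

For $f=R$, the diameters of the pieces of depth $n$ tend to zero uniformly.

## 4. Invariant line fields

**Proposition 4.1.** *If $R$ carries an invariant line field on $J$, then $R$ is a flexible Lattès map.*

*Proof.* Since $K\cap J$ has area zero, the support of the line field meets $K(F)$ in positive area. As $U$ has countably many components, one of two cases occurs.

*Case 1: the orbit of some point $x\in K(F)$ of the support, at which the line field is almost continuous, visits infinitely many components of $U$.*

Suppose it first visits a given component at time $n$. The pieces $F^j(P_{n+1}(x))$, $0\le j\le n$, are pairwise disjoint, since an inclusion would produce an earlier visit. Hence $F^{n+1}|P_{n+1}(x)$ has bounded degree.

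Take one more step, using a domain $U'_+$. We obtain simply connected domains shrinking to $x$, which iterates of $R$ map with bounded degree onto a component of $V_+$, sending $x$ into $V$.

By the Koebe theorem, after linear rescaling at $x$, a subsequence of these iterates converges to a non-constant holomorphic map. The rescaled line fields converge in measure to a constant one. So the line field is holomorphic on an open subset of $J$. By [Mc, Lemma 3.16], this forces $R$ to be a flexible Lattès map. (This is the argument of [Mc, Theorem 3.17].)

*Case 2: the support meets $K(F_0)$ in positive area, where $F_0$ is the restriction of $F$ to finitely many components $U_i$.*

Choose a round disc $\Delta\Supset V$ and smooth discs $\hat V^s\Supset V^s$ close to $V^s$. Let $\hat U_i\Supset U_i$ be the corresponding pull-backs. We may assume that their closures are disjoint and contained in $V$. We may also assume that they miss the finitely many points at which critical orbits of $F_0$ first leave $\bigcup U_i$.

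Choose quasiconformal diffeomorphisms $\eta_s:\hat V^s\to\Delta$, equal to the identity on $V^s$, with $\eta_s^{-1}$ conformal on all of $V$. Put $G=\eta_s\circ F$ on $\hat U_i$, where $F(U_i)=V^s$.

Each $G$-orbit passes at most once through the set where $G$ is not holomorphic. By straightening [DH], [LM], $G$ is quasiconformally conjugate near its non-escaping set $K(G)$ to a polynomial. The conjugacy takes $K(G)$ to the filled Julia set and is conformal almost everywhere on $K(G)$.

Every non-escaping critical point of $G$ lies in $K(F_0)$. The iterates of its component in $K(G)$ are connected subsets of $V$. That component therefore lies in a fibre of $F$, and is a single non-periodic point.

A polynomial whose filled Julia set has no periodic critical component has a Cantor Julia set [KS], [QY]. A Cantor Julia set carries no invariant line field [YZ]. But our line field on $K(F_0)$ spreads by pull-back to one. So Case 2 is impossible. ∎

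## 5. The parameter space

Let $\nu$ be the number of distinct critical points of $R$. There is a holomorphic family $Q_\lambda$ of degree $d$ over a ball $\mathbb B\subset\mathbb C^{\nu+3}$ about 0, with these properties:

- $Q_\lambda=R$ if and only if $\lambda=0$;
- each critical point $c$ continues holomorphically to a critical point $c(\lambda)$ of the same multiplicity.

To construct it, postcompose $R$ near each critical point $c$ with $z\mapsto z+w_c\chi_c(z)$, where $\chi_c$ is a bump function in a chart at $R(c)$. Make the result rational by precomposing with the inverse of the normalized solution of its Beltrami equation. Then precompose with a Möbius map $M$ near the identity. The parameter is $\lambda=(w,M)$.

Write $v_c(\lambda)=Q_\lambda(c(\lambda))$. We shrink $\mathbb B$ finitely many times below.

**Lemma 5.1.** *There are a holomorphic map $e:\mathbb B\to\mathbb C^{\nu+3-|C|}$ with $e(0)=0$, and a holomorphic motion $H_\lambda$ of the sphere over $\mathbb B$, such that for $\lambda\in\Lambda:=e^{-1}(0)$:*

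*(a) $Q_\lambda\circ H_\lambda=H_\lambda\circ R$ on $K$;*

*(b) $H_\lambda$ is conformal near the attracting cycles, and $H_\lambda(c)=c(\lambda)$ for every Fatou critical point $c$;*

*(c) $H_\lambda$ fixes three given points of $K$.*

*Proof.* **Equations.** We impose one equation for each Fatou critical point.

- For a superattracting cycle, require each critical point on it to map to the next one at the same time as for $R$. Böttcher coordinates then give a conformal conjugacy $\varphi_\lambda$ near the cycle, close to the identity.
- For any other attracting cycle, select a critical point $c$ in its basin with infinite orbit, and assign to $c$ the equation that the multiplier is constant. Koenigs coordinates give $\varphi_\lambda$. Normalize it by $\varphi_\lambda(R^k(c))=Q_\lambda^k(c(\lambda))$ for a fixed large $k$.
- For every remaining Fatou critical point, impose this last identity.

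Extend the equations holomorphically to $\mathbb B$, and let $\Lambda_0$ be their zero set.

For small $\lambda\in\Lambda_0$, finitely many lifts extend $\varphi_\lambda$ to any prescribed compact subset of the Fatou set. The extension is a conjugacy close to the identity and holomorphic in $\lambda$. To lift at a critical point $c$ we need $\varphi_\lambda(R(c))=v_c(\lambda)$. This holds because $\varphi_\lambda^{-1}(v_c(\lambda))$ is close to $R(c)$ and has the same image under $R^{k-1}$.

**A motion near the attractors.** Choose a smooth metric in which $R$ is expanding on a neighbourhood of $K\cap J$. Take a compact subset $E$ of the Fatou set whose interior contains $R(E)$ and the Fatou critical points. Take it so large that $K\setminus\operatorname{int}E$ lies in that neighbourhood. Put $E'=R^{-1}(E)$. If $J=\hat{\mathbb C}$, these sets are empty.

Using local extensions and a partition of unity in $z$, extend $\varphi_\lambda$ near $E'$ to maps $\tilde\varphi_\lambda$, $\lambda\in\mathbb B$, smooth in $z$ and holomorphic in $\lambda$. Let $\chi$ be a smooth function equal to 1 near $E$ and supported in $\operatorname{int}E'$. On a small neighbourhood $A$ of $E'$ put
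$$\psi_\lambda=\chi\,\tilde\varphi_\lambda+(1-\chi)\,Q_\lambda^{-1}\circ\tilde\varphi_\lambda\circ R,$$
using the branch close to the identity. Then $\psi_\lambda$ is $C^1$-close to the identity, hence injective. It satisfies $Q_\lambda\psi_\lambda=\psi_\lambda R$ on $A\setminus E'$. For $\lambda\in\Lambda_0$ it equals $\varphi_\lambda$.

**The motion of $K$.** Put $H_\lambda=\psi_\lambda$ on $K\cap E'$. For $z\in K\setminus E'$, require $H_\lambda(z)$ to be the $Q_\lambda$-preimage of $H_\lambda(R(z))$ near $z$. By expansion, this is a contracting fixed point problem for maps uniformly close to the identity. Its solution is holomorphic in $\lambda$ and equals $\psi_\lambda$ on $K\cap A$.

Suppose $H_\lambda(z)=H_\lambda(z')$. The orbits of $z$ and $z'$ stay close until one of them enters $E'$. If neither ever does, expansion gives $z=z'$. Otherwise both are in $A$ at that time, so they coincide there, and local injectivity of $R$ gives $z=z'$.

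Thus $H_\lambda$ is a holomorphic motion of $K$. Extend it to the sphere, and add the three equations in (c). ∎

## 6. The parapuzzle

Let $\Omega_1$ be the intersection of $\Lambda$ with a small closed ball about 0. Let $f$ be as in §3. For $\lambda\in\Omega_1$ and $n\geq1$, an *$n$-equivalence* from $f$ to $Q_\lambda$ is an orientation-preserving homeomorphism $h$ of the sphere such that
$$h=H_\lambda\ \text{on }K,\qquad h(c)=c(\lambda)\ \ (c\in C),\qquad h\circ f=Q_\lambda\circ h\ \text{on }K_n(f)\cup(\hat{\mathbb C}\setminus V).$$

If $P$ is a piece of depth at most $n$, other than a component of $V$, then
$$Q_\lambda:h(P)\to h(f(P))\ \text{ is proper, of the same degree as }f|P.\tag{3}$$
This follows from the argument principle, since the boundary maps are conjugate and $Q_\lambda(h(P))$ is small.

For the same reason, if $W$ is a landing domain with $R^m(W)=V^s$, then $Q_\lambda^m$ maps $H_\lambda(W)$ conformally onto $H_\lambda(V^s)$. So any homeomorphism $h:\overline V\to H_\lambda(\overline V)$ equal to $H_\lambda$ on $\partial V$ can be *spread* to the sphere: use $H_\lambda$ on $K$ and $Q_\lambda^{-m}hR^m$ on $W$. The result is a homeomorphism, because the landing domains form a null family. It is a conjugacy outside $V$. By the gluing lemma it is quasiconformal if $h$ is.

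Put $t_c=f(c)$ and $I_n=\{c\in C:t_c\notin K_{n-1}(f)\}$. Let $P_n^c$ be the piece of depth $n$ containing $t_c$, when there is one.

An *$n$-family* for $f$ is a locally closed set $\Omega_n\subset\Omega_1$ with a continuous family of $n$-equivalences $h_{n,\lambda}$, such that the map
$$\Theta_n=(\theta_n^c)_{c\in I_n}:\Omega_n\to\prod_{c\in I_n}P_{n-1}^c,\qquad\theta_n^c(\lambda)=h_{n,\lambda}^{-1}(v_c(\lambda)),$$
is proper. Its values lie in this product by (3). The family is *essential* if $\Theta_n$ is.

**A 1-family for $R$.** For $c\in C$, choose diffeomorphisms $\sigma_\lambda^c$ with compact support in $P_0^c$ that move $R(c)$ to $H_\lambda^{-1}(v_c(\lambda))$. Choose them continuous in $\lambda$, with $\sigma_0^c=\mathrm{id}$. Put $\sigma_\lambda^s=\mathrm{id}$ for $s\in S\setminus C$.

On $\overline{V^s}$, let $h_{1,\lambda}$ be the solution of $Q_\lambda h_{1,\lambda}=H_\lambda\sigma_\lambda^sR$ close to the identity. It exists because the critical values match. On $\partial V$ it equals $H_\lambda$, by Lemma 5.1(a) and local injectivity of $Q_\lambda$. Spreading gives quasiconformal 1-equivalences. The map $\Theta_1$ is proper because $\Omega_1$ is compact.

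**Lemma 6.1.** *Every $n$-family gives rise to an $(n+1)$-family with $\Omega_{n+1}$ relatively compact in $\Omega_n$ and $h_{n+1,\lambda}=h_{n,\lambda}$ on $K_n(f)$. If the first family is essential, so is the second.*

*Proof.* Define
$$\Omega_{n+1}=\{\lambda\in\Omega_n:\ \theta_n^c(\lambda)\in P_n^c\text{ for }c\in I_{n+1},\ \ \theta_n^c(\lambda)=t_c\text{ for }c\in I_n\setminus I_{n+1}\}.$$
This set is relatively compact in $\Omega_n$, because $\Theta_n$ is proper and $P_n^c\Subset P_{n-1}^c$.

For $c\in I_{n+1}$, identify $\overline{P_n^c}$ with the closed unit disc. Let $\sigma_\lambda^c$ be the homeomorphism that moves $t_c$ to $\theta_n^c(\lambda)$, is affine on the segments from $t_c$ to the boundary, and is the identity outside $P_n^c$. For other $c$, put $\sigma_\lambda^c=\mathrm{id}$.

Put $h_{n+1,\lambda}=h_{n,\lambda}$ on $K_n(f)\cap\overline V$. On a piece $P\subset V$ of depth $n$, define it by
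$$Q_\lambda\circ h_{n+1,\lambda}=h_{n,\lambda}\circ\sigma_\lambda\circ f,\qquad h_{n+1,\lambda}=h_{n,\lambda}\text{ on }\partial P.$$
Here $\sigma_\lambda=\sigma_\lambda^c$ if $P$ contains $c\in C$, and $\sigma_\lambda=\mathrm{id}$ otherwise. By (3) and the matching of the branch values, this lift exists, is unique, and sends $c$ to $c(\lambda)$.

Spread the resulting map to the sphere. Since the pieces form a null family, we obtain homeomorphisms depending continuously on $\lambda$. They are $(n+1)$-equivalences, because $\sigma_\lambda$ is the identity on $K_n(f)$.

It remains to compare $\Theta_{n+1}$ with $\Theta_n$. Fix $c\in I_{n+1}$, and put $P=P_n^c$ and $u_\lambda=h_{n+1,\lambda}^{-1}h_{n,\lambda}|\overline P$. Let $a-1$ be the landing time of $P$ in $V$, so that $P'=f^a(P)$ has depth $n-1$. Then
$$f^a\circ u_\lambda=\sigma_\lambda^{-1}\circ h_{n,\lambda}^{-1}\circ Q_\lambda^a\circ h_{n,\lambda},$$
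where $\sigma_\lambda$ is the identity on a neighbourhood of $\partial P'$ that does not depend on $\lambda$.

Since $\Omega_{n+1}$ is relatively compact in $\Omega_n$, the right side is equicontinuous at each point of $\partial P$. Now $u_\lambda$ fixes $\partial P$, and connected sets with small $f^a$-image are small. So the maps $u_\lambda$ are also equicontinuous at each point of $\partial P$. As $\theta_{n+1}^c=u_\lambda(\theta_n^c)$, we get
$$\theta_n^c(\lambda_k)\to x\in\partial P\quad\Longrightarrow\quad\theta_{n+1}^c(\lambda_k)\to x.$$

The map $(\theta_n^c)_{c\in I_{n+1}}:\Omega_{n+1}\to\prod P_n^c$ is proper. By the last implication, the straight-line homotopy from this map to $\Theta_{n+1}$ is proper. In particular $\Theta_{n+1}$ is proper. Lemma 2.2(a) and (b) give the last assertion. ∎

**Lemma 6.2.** *Let $\lambda\in\Omega_1$. Suppose that for all large $n$ there are $n$-equivalences $h_n$ from $f$ to $Q_\lambda$, with $h_{n+1}=h_n$ on $K_n(f)$. Suppose no critical fibre of $f$ is periodic. Then the first return map $\tilde F$ of $Q_\lambda$ to $H_\lambda(V)$ is a dynamically natural, non-renormalizable box mapping. Moreover, $h_n$ converges uniformly to a surjection $h$ with $h\circ f=Q_\lambda\circ h$.*

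*Proof.* By Lemma 5.1, the pair $H_\lambda(V)\Subset H_\lambda(V_+)$ satisfies (1) for $Q_\lambda$. The orbits of the critical points outside $H_\lambda(V)$ avoid $H_\lambda(V_+)$. The map $h_{1,\lambda}$ matches the branches of $F$ with those of $\tilde F$. So the proofs of (N1) and (N2) in §3 apply to $\tilde F$.

By (3), the pieces of depth $n$ for $Q_\lambda$ are the $h_n$-images of those for $f$. This correspondence respects inclusions and dynamics. Hence no critical fibre of $\tilde F$ is periodic, and by Theorem 2.1(a) all its fibres are points.

It follows that the diameters of the $Q_\lambda$-pieces tend to zero uniformly with the depth. Otherwise, since each depth is a null family, König's lemma would give an infinite nest of pieces with diameters bounded below. Its image in $H_\lambda(V)$ under the landing map would define a non-trivial fibre.

For $m\ge n$, the maps $h_m$ and $h_n$ agree on $K_n(f)$ and send each piece of depth $n$ to the same disc. So $(h_n)$ converges uniformly, and the limit is onto. It is a semiconjugacy by (3). ∎

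## 7. Proof of Theorem A

Assume now that $R$ is not a flexible Lattès map. Apply Lemma 6.1 repeatedly with $f=R$. In this case $I_n=C$, each $\Omega_n$ is an open subset of $\Omega_1$ containing 0, and $h_{n,0}=\mathrm{id}$.

**Lemma 7.1.** *$\bigcap_n\Omega_n=\{0\}$.*

*Proof.* Let $\lambda$ lie in the intersection. The fibres of $R$ are points, and no point of $C$ is periodic, so Lemma 6.2 applies. The pieces of both maps shrink, so the inverses $h_{n,\lambda}^{-1}$ converge as well.

The limit is thus a topological conjugacy. It agrees on $V\setminus U$ with the quasiconformal map $h_{1,\lambda}$. Theorem 2.1(b) gives a quasiconformal conjugacy between $F$ and $\tilde F$ with the same values on $V\setminus U$. Spreading it gives a quasiconformal conjugacy $\Phi$ between $R$ and $Q_\lambda$, equal to $H_\lambda$ on $K$.

The Beltrami coefficient of $\Phi$ is $R$-invariant. It vanishes on the Fatou set by Lemma 5.1(b), and almost everywhere on $J$ by Proposition 4.1. So $\Phi$ is a Möbius map fixing three points. Hence $Q_\lambda=R$ and $\lambda=0$. ∎

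Since $\Omega_{n+1}\Subset\Omega_n$, the sets $\Omega_n$ shrink to 0. In particular, they are open in $\Lambda$ for large $n$.

**Lemma 7.2.** *For large $n$, the $(n+1)$-family for $R$ is essential.*

*Proof.* By the proof of Lemma 6.1, it suffices to show that
$$\Theta=\Theta_n|\Omega_{n+1}:\Omega_{n+1}\to\prod_cP_n^c$$
is essential. Let $R^{m_c}$ map $P_n^c$ onto the component $V^{s_c}$ of $V$. Put $\pi=\prod_cR^{m_c}$ and $y_c=R^{m_c}(R(c))$. By (3), the formula
$$T_c(\lambda)=H_\lambda^{-1}\big(Q_\lambda^{m_c}(v_c(\lambda))\big)$$
defines a map $T:\Omega_{n+1}\to\prod_cV^{s_c}$.

Both $T$ and $\pi\circ\Theta$ extend continuously to the compact closure of $\Omega_{n+1}$. At a boundary point, some $\theta_n^c$ lies in $\partial P_n^c\subset K_n(R)$. The $c$-coordinates of the two maps then coincide and lie in $\partial V^{s_c}$. So, identifying each $\overline{V^s}$ with the closed unit disc, the straight-line homotopy between them is proper.

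Suppose $\Theta$ is not essential. By Lemma 2.2(c), a modification of $\Theta$ omits the finite set $\pi^{-1}(y)$. So $\pi\circ\Theta$ is not essential, and neither is $T$. Let $T^*$ be a modification of $T$ omitting $y$.

Write $\Omega_{n+1}=O\cap\Lambda$, with $O\subset\mathbb B$ open, such that the functions
$$\Psi_c(\lambda)=Q_\lambda^{m_c}(v_c(\lambda))-H_\lambda(y_c)$$
are holomorphic on $O$. The map $\big(H_\lambda(T_c^*(\lambda))-H_\lambda(y_c)\big)_c$ is a modification of $\Psi|\Omega_{n+1}$ without zeros. By Tietze's theorem it extends to a modification $\Psi^*$ of $\Psi$ on $O$. Then $(\Psi^*,e)$ is a modification, without zeros, of the holomorphic map
$$(\Psi,e):O\subset\mathbb C^{\nu+3}\longrightarrow\mathbb C^{\nu+3}.$$

The zero set of $(\Psi,e)$ is $T^{-1}(y)$. It is compact and analytic, hence finite, and it contains 0. Isolated zeros of holomorphic maps have positive index. So $(\Psi,e)$ has positive Brouwer degree over 0, and every modification of it has a zero. This is a contradiction. ∎

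*Proof of Theorem A.* Choose $N\geq1$ such that the $R$-pieces of depth $N$ have diameter less than $\varepsilon/4$. Choose $n_0\ge N$ such that the $n_0$-family for $R$ is essential and, for all $\lambda\in\Omega_{n_0}$,
$$\operatorname{dist}(Q_\lambda,R)<\varepsilon,\qquad\operatorname{dist}(h_{N,\lambda},\mathrm{id})<\varepsilon/4.$$
Choose $\delta$ with $B(R(c),\delta)\subset P_{n_0}^c$ for every $c\in C$.

Let $g$ be a $\delta$-perturbation. Each $\xi_c$ preserves all $R$-pieces of depth at most $n_0$. Therefore $K_n(g)=K_n(R)$ for $n\le n_0$, the two maps agree on these sets, and $g(c)\in P_{n_0}^c$. So the essential $n_0$-family for $R$ is also an essential $n_0$-family for $g$.

Continue from this family by Lemma 6.1, now with $f=g$. All the resulting sets are non-empty, and each is relatively compact in the preceding one. So they have a common point $\lambda$. Put $Q=Q_\lambda$, $c_Q=c(\lambda)$ and $h_n=h_{n,\lambda}$.

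For $n\ge N$, the map $h_n$ agrees with $h_N$ on $K_N(R)$ and sends each piece $P$ of depth $N$ onto $h_N(P)$. Hence $\operatorname{dist}(h_n,\mathrm{id})\le\varepsilon/2$.

Given $i$, take $n\ge n_0+i$. If $c\in K_n(g)$, then $Q^i(c_Q)=h_n(g^i(c))$. Otherwise, by (3), there is a piece $P$ of depth $N$ with $g^i(c)\in P$ and $Q^i(c_Q)\in h_N(P)$. In both cases part 1 follows.

A periodic critical fibre of $g$ would be a set $Z$ of the kind excluded in part 2. So part 2 follows from Lemma 6.2. ∎

## 8. Backward contraction

Let $R$ be BC($r$) without parabolic cycles. Then no orbit in the Fatou set accumulates on $J$. We use the following classical lemma.

**Lemma 8.1.** *There is $\eta>0$ with the following property. Let $\varphi_k:\mathbb D\to\hat{\mathbb C}$ be holomorphic maps such that the sets $X_k=R^{n_k}(\varphi_k(\mathbb D))$ have diameter less than $\eta$. Then $(\varphi_k)$ is normal. All its limits are constant if either*

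*(a) $X_k$ converges to a point of $J$, or*

*(b) $\varphi_k(0)\in J$ and $n_k\to\infty$.*

*Proof.* Take $\eta$ smaller than the distance between two repelling cycles of period at least 3. Each $\varphi_k$ omits one of them, which gives normality.

If a limit $\varphi$ is non-constant, a fixed disc $\Delta$ about $\varphi(0)$ lies in $\varphi_k(\mathbb D)$ along a subsequence. In case (a) this forces $n_k\to\infty$. In both cases $\Delta$ cannot meet $J$, since otherwise $R^{n_k}(\Delta)\supset J$ for large $k$. This contradicts (b). In case (a) it gives a Fatou orbit accumulating on $J$, which is impossible. ∎

*Proof of Theorem B.*

**Step 1: pull-backs of a neighbourhood of $C$ shrink.** Put $a=\sqrt r$ and fix a small $\delta_0$. For $\delta\le\delta_0$, a *$\delta$-branch* is a univalent branch of some $R^{-n}$, $n\ge0$, on some $\tilde B(c,a\delta)$. The hyperbolic diameter of $\tilde B(c,\delta)$ in $\tilde B(c,a\delta)$ is bounded. So Lemma 8.1 gives:

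- **(i)** The images of $\tilde B(c,\delta)$ under $\delta$-branches are uniformly small as $\delta\to0$.
- **(ii)** For fixed $\delta$, the $\delta$-branches are equicontinuous on $\tilde B(c,\delta)$, and their images of this set shrink as $n\to\infty$.

Given a pull-back of $\tilde B(c,\delta)$, pull back $\tilde B(c,a\delta)$ along the same chain. If it first meets a critical point $c'$ at step $i+1$, then $c'\in C$ and its $i$-th pull-back contains $R(c')$. By BC($r$), that pull-back has diameter less than $\delta/a$. So the next one lies in $\tilde B(c',\delta/a)$.

Repeating this, every pull-back of $\tilde B(\delta)$ is obtained by applying a $\delta$-branch, a $\delta a^{-1}$-branch, and so on, separated by single steps of $R^{-1}$ and ending with a branch. The $\delta a^{-k}$-branch is applied to a subset of $\tilde B(\delta a^{-k})$.

Take $\delta=\delta_0$ and $\varepsilon>0$. By (i), there is $k_0$ such that the result has diameter less than $\varepsilon$ whenever more than $k_0$ branches occur. If at most $k_0$ occur and the order is large, one branch has large order. By (ii) its image is very small, and it stays smaller than $\varepsilon$ under the boundedly many remaining operations. So the pull-backs of $\tilde B(\delta_0)$ shrink uniformly.

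**Step 2: pull-backs of small discs stay small.** We adapt Mañé's covering argument [Ma]. Fix $b>0$ with $B(C,2b)\subset\tilde B(\delta_0)$.

For $x\in J$, small $\rho$ and $y\in B(x,\rho)$, let $D_y$ be the disc about $y$ of radius $(\rho-\operatorname{dist}(x,y))/4$. The doubled disc $2D_y$ is covered by at most $M$ discs $D_{y'}$, where $M$ is universal.

Let $\varepsilon\in(0,b)$ be so small that preimage components of sets of diameter at most $M\varepsilon$ have diameter less than $b$.

Choose $\varepsilon_1>0$ as follows. Let $X$ be a domain of diameter at most $\varepsilon_1$, or a preimage component of one. We require that $\operatorname{diam}X<\varepsilon$ and that, if $X$ meets $B(C,b)$, all pull-backs of $X$ have diameter less than $\varepsilon$. This is possible by Step 1 for large orders and by continuity for bounded orders.

Finally choose $\rho$ so small that, for all $x\in J$:

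- $B(x,\rho)$ has diameter at most $\varepsilon_1$ and misses the Fatou critical orbits;
- every univalent inverse branch on a disc $2D_y$ maps $D_y$ to a set of diameter at most $\varepsilon_1$.

The second condition can be met by Lemma 8.1(a).

Call a chain of successive pull-backs $D_y=W_0,W_1,\dots,W_n$ *free* if no member meets $B(C,b)$. We prove the following by induction on $n$, for all $y$ simultaneously:

> Along every free chain of length $n$, the disc $2D_y$ pulls back univalently, so that $\operatorname{diam}W_n\le\varepsilon_1$. For every chain of length $n$, $\operatorname{diam}W_n<\varepsilon$.

The case $n=0$ is clear. Consider a chain of length $n+1$. If it is not free, apply the choice of $\varepsilon_1$ to its first member that meets $B(C,b)$.

If it is free, the $n$-th pull-back of $2D_y$ is univalent. It is covered by the images of at most $M$ connected sets $D_{y'}\cap2D_y$, and each image has diameter less than $\varepsilon$ by induction. So the next pull-back of $2D_y$ has diameter less than $b$. It contains $W_{n+1}$, which misses $B(C,b)$. Hence it contains no critical point and is univalent. This completes the induction.

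Since $\varepsilon$ can be arbitrarily small, all pull-backs of small discs centred on $J$ are uniformly small.

**Step 3: conclusion.** Fix one choice of $\varepsilon$ and $\rho$, and consider a long chain $W_0=B(x,\rho/4),\dots,W_n$. If it stops being free by time $n/2$, its first non-free member lies in $\tilde B(\delta_0)$, and $W_n$ is small by Step 1. Otherwise $W_{\lfloor n/2\rfloor}$ is small by Lemma 8.1(b). It meets $J$, so $W_n$ is small by Step 2. All these estimates are uniform in $x$. ∎

*Proof of Corollary C.* We may assume $\varepsilon$ is small. By Theorems A and B, it suffices to exclude a set $Z\ni c$ as in Theorem A(2). Suppose one exists, and put $Z_i=g^i(Z)$.

Consider the indices $0\le i<p$ for which $Z_i$ meets some $\tilde B(c_i,\delta)$. Let $\rho$ be the maximum of $\operatorname{dist}(R(z),R(c_i))$ over these $i$ and all $z\in Z_i$. The number $\rho$ is small when $\varepsilon$ and $\delta$ are.

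The $g$-orbit of $g(c)$ is its $R$-orbit, so $g^p(c)\in Z\setminus\tilde B(\kappa\delta)$. Hence $\rho\ge\kappa\delta$.

Let $i$ attain the maximum. Let $j>i$ be the next such index, or $j=p$ if there is none. For every $\rho'>\rho$, the set $Z_{i+1}$ lies in a pull-back of $\tilde B(\rho')$ of order $j-i-1$. This order is at least 1 because $R(C)\cap C=\emptyset$.

The set $Z_{i+1}$ meets $B(R(c_i),\delta)$, so BC($r$) gives $\operatorname{diam}Z_{i+1}\le\max\{\delta,\rho/r\}$. Since $R(Z_i)\subset Z_{i+1}\cup B(R(c_i),\delta)$, we obtain
$$\rho<\delta+\max\{\delta,\rho/r\}.$$
This contradicts $\rho\ge\kappa\delta$. ∎

## 9. Hyperbolic approximation and the Lattès exception

*Proof of Corollary D.* We use two known facts. The support of the bifurcation measure contains all strictly postcritically finite maps, including the flexible Lattès maps [BE], [BG]. It is contained in the closure of the hyperbolic maps ([BB]; see also [BG]). So we may assume that $R$ is not a flexible Lattès map.

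If $J\ne\hat{\mathbb C}$, let $y$ be a non-periodic point in an attracting basin. If $J=\hat{\mathbb C}$, let $y$ be a non-periodic preimage of a repelling cycle that meets no critical orbit. Take $\varepsilon$ small, and a small $\delta$ as in Theorem A.

For large $k$, choose $t_c\in R^{-k}(y)\cap B(R(c),\delta)$ for every $c\in C$. Let $X$ be the union of the orbits of these points. Then $X\cap C=\emptyset$, and $t_c\notin R(X)$ because $y$ is not periodic.

So we can choose $\xi_c$ to move $R(c)$ to $t_c$ and to fix the finite set $R(X\cap\tilde B(c,\delta))$. The resulting perturbation $g$ equals $R$ on $X$. Let $Q$ be given by Theorem A(1).

In the first case, all critical orbits of $Q$ converge to attracting cycles, so $Q$ is hyperbolic.

In the second case, every critical orbit of $Q$ eventually stays near the continuation of the repelling cycle, and therefore lands on it. So $Q$ is strictly postcritically finite. Letting $\varepsilon\to0$ shows that $R$ lies in the support of the bifurcation measure, and hence is a limit of hyperbolic maps. ∎

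*Proof of Proposition E.* Let $R$ be a flexible Lattès map. It is topologically expanding, and it is BC($r$) for every $r$ [RL, Theorem A]. It has $2d-2$ simple critical points. Its postcritical set $P$ consists of four non-critical points.

For $Q$ near $R$, continue the points $x\in P$ holomorphically to points $\pi_x(Q)$ with $Q(\pi_x(Q))=\pi_{R(x)}(Q)$. In local charts put
$$\chi_c(Q)=Q(c_Q)-\pi_{R(c)}(Q).$$

Suppose a tangent vector $\dot Q$ at $R$ is annihilated by $d\chi$ and $d\pi$. Then $\dot Q$ vanishes on $C\cup P$. So $\dot Q/R'$ is a holomorphic vector field on the sphere with four zeros, and $\dot Q=0$. Thus $\dim\ker d\chi\le4$.

On the other hand, $\chi$ vanishes on the four-dimensional manifold of Lattès deformations of $R$, parametrized by the positions of the four postcritical points. The space of rational maps has dimension $2d+1$, so $d\chi$ has rank $2d-3$.

Choose $c_0$ such that the $d\chi_c$, $c\ne c_0$, are independent. Near $R$, the common zero set of these $\chi_c$ is a four-dimensional manifold, so it is the Lattès manifold. Hence $\chi_{c_0}$ vanishes on it.

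Fix a repelling cycle $\mathcal O$ disjoint from $P$. Take an iterated preimage of $\mathcal O$ near the cycle on which $c_0$ lands. Pull it back along that cycle, and then along the orbit of $R(c_0)$. This gives points $t$ arbitrarily near $R(c_0)$ whose orbits land on $\mathcal O$ and stay a fixed distance from $C$. Let $g$ be a $\delta$-perturbation that changes $R$ only near $c_0$, with $g(c_0)=t$. For small $\delta$ it satisfies the orbit hypothesis of Corollary C.

Suppose $Q$ satisfies Theorem A(1) for a small $\varepsilon$. Expansion on $P$ gives $\chi_c(Q)=0$ for $c\ne c_0$, and hence $\chi_{c_0}(Q)=0$. So the orbit of the corresponding critical value stays near $P$, and it cannot shadow an orbit that reaches $\mathcal O$.

Thus part 1 fails. A semiconjugacy as in part 2 would imply part 1, so none exists. ∎
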